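# Building a resistance from the fewest resistors

Claude

*Autonomous unpublished manuscript*

**Abstract.** For relatively prime $p\le q$, the least number of unit resistors in a network of effective resistance $q/p$ is $q/p+(\gamma+o(1))\log p$, where $\gamma=2/\log(27/8)$. For tilings of a $p\times q$ rectangle by squares we prove a formula of the same shape, with an inexplicit constant, for almost all rectangles.

## 1. Introduction

A workshop stocks only one-ohm resistors. An order comes in for exactly $q/p$ ohms. How many resistors have to be soldered together?

A **network** is a finite connected multigraph with two terminals and resistance $1$ on each edge. Let $\rho(x)$ be the least number of edges in a network of effective resistance $x$. Let $s(x)$ be the least number of squares, of any sizes, which tile an $x\times1$ rectangle. Tilings correspond to planar networks [BSST], so $\rho\le s$. Kenyon [Ke] proved that for relatively prime $p<q$,
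$$\max\{q/p,\log_2q\}\le\rho(q/p)\le s(q/p)\le q/p+C\log p,$$
and asked for the best constants in the tiling problem. The later results of Walters [W] on tilings, of Bourgain [B] on sums of continued fractions, and of Chan, Kontorovich and Pak [CKP] on simple planar graphs also determine such costs only up to a constant factor.

For networks we find the best constants, and they coincide. Put
$$\beta=\tfrac12\log\tfrac{27}8=0.6081\ldots,\qquad \gamma=1/\beta=1.6442\ldots$$

**Theorem 1.** *For all relatively prime $p\le q$,*
$$\frac qp+\gamma\log p\ \le\ \rho\Big(\frac qp\Big)\ \le\ \frac qp+(\gamma+o(1))\log p,$$
*where $o(1)\to0$ as $p\to\infty$, uniformly in $q$.*

**Remark.** To first order, then, the arithmetic of $q/p$ plays no role. Among fractions of a given size and denominator, the hardest costs the same as the easiest.

The constant comes from a second question in [Ke], which asks for the supremum of $\kappa(G)^{1/m}$ over all graphs. Here $\kappa(G)$ is the number of spanning trees and $m$ the number of edges. The regular case is due to McKay [M].

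**Theorem 2.** *Every multigraph with $m$ edges has at most $(27/8)^{m/2}$ spanning trees. The number $27/8$ is best possible.*

The number of resistances obtainable from $m$ equal resistors was studied for series-parallel networks by Amengual [A] and Khan [Kh], and has been tabulated for general networks [O]. We obtain its growth rate.

**Corollary 3.** *Networks with at most $m$ edges have $(27/8)^{m+o(m)}$ distinct effective resistances.*

Our construction does not preserve planarity. By a different argument we show that the tiling problem also has a single constant, for almost all rectangles.

**Theorem 4.** *There is a constant $\gamma_\square\ge\gamma$ with the following property. For each $\epsilon>0$ there is $\delta>0$ such that*
$$|s(q/p)-\gamma_\square\log p|\le\epsilon\log p$$
*for all but $O(X^{2-\delta})$ of the relatively prime pairs with $p\le X$ and $p\le q<2p$.*

We do not determine $\gamma_\square$, and the squares in this theorem need not have integer sides.

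The main work is the upper bound in Theorem 1. Section 4 builds one network whose conductance has a nearly maximal numerator, with no control over its value. Sections 5–7 turn copies of this one block into any prescribed resistance, at negligible extra cost. Theorem 4 is proved in Section 8.

## 2. Series and parallel

The obvious method is to combine resistors in series and in parallel. With $m$ resistors the denominator is then at most the Fibonacci number $F_{m+1}$ (see [Kh]), so the cost is at least $2.07\log p$. To do better one needs graphs with more spanning trees. Indeed, Kirchhoff's formula for the resistance between $a$ and $b$ is
$$R=\kappa(G_{ab})/\kappa(G),\tag{1}$$
where $G_{ab}$ is $G$ with $a$ and $b$ identified.

We use two facts from [M] and [Ly]. If $\pi_j$ is the probability that simple random walk on the $4$-regular tree is at its starting point at time $j$, then
$$\log4-\sum_{j\ge1}\pi_j/j=2\beta.\tag{2}$$
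If $H$ runs through connected $4$-regular graphs with $n$ vertices and girth tending to infinity, then
$$\log\kappa(H)=2\beta n+o(n).\tag{3}$$

We also use Kenyon's upper bound, in the following form. For a positive rational $x$ with denominator $p$,
$$s(x)=s(1/x)\le\max\{x,1/x\}+C\log p,\tag{4}$$
where $C$ is absolute.

## 3. The lower bound

Csikvári and Szegedy proved the next result and used it to reprove McKay's bound. We apply it with weights depending on the degrees.

**Theorem 5 (Csikvári–Szegedy [CS]).** *Let $G$ be a simple graph with $m$ edges and let $0\le x<1$. There is a positive definite matrix $\Sigma$, indexed by the vertices, with $\Sigma_{vv}=1$ for all $v$, with $\Sigma_{uv}=x$ for all edges $uv$, and with $\det\Sigma\ge(1-x^2)^m$.*

Parallel edges only weaken the conclusion, so we may allow them.

**Lemma 6.** *If a connected loopless multigraph has $m\ge1$ edges and $n_6$ vertices of degree at least $6$, then*
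$$\log\kappa\le\beta m+\tfrac98-\tfrac1{20}n_6.$$

**Proof.** Let $d_v$ be the degree of $v$, and put $y_v=(8+d_v)/(3d_v)\le3$. Take $\Sigma$ from Theorem 5 with $x=1/3$, and set $\Sigma'_{uv}=\frac38\sqrt{y_uy_v}\,\Sigma_{uv}$. Let $L$ be the Laplacian with $1$ added to one diagonal entry, so that $\det L=\kappa$. The eigenvalues of $L\Sigma'$ are positive. Using $\log t\le t-1$ twice,
$$\log\det(L\Sigma')\le\operatorname{tr}(L\Sigma'-I)\le\frac98+\frac14\sum_{uv\in E}(1-\sqrt{y_uy_v})\le\frac98-\frac18\sum_vd_v\log y_v.$$
Now $\det\Sigma'\ge(8/9)^m\prod_v\frac38y_v$ and $\beta=\log\frac98+\frac12\log\frac83$. Hence
$$\log\kappa\le\beta m+\frac98+\sum_v\Phi(d_v),\qquad \Phi(d)=\Big(1-\frac d4\Big)\log\frac83+\Big(1+\frac d8\Big)\log\frac{3d}{8+d}.$$
We have $\Phi''(d)=\frac1{d(8+d)}-\frac1{d^2}<0$, and
$$\Phi(3)=-0.0307\ldots,\quad\Phi(4)=0,\quad\Phi(5)=-0.0126\ldots,\quad\Phi(6)=-0.0506\ldots$$
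So $\Phi\le0$ at every positive integer, and $\Phi(d)<-1/20$ for $d\ge6$. $\square$

**Proof of Theorem 2.** We may assume $G$ is connected and loopless. Apply Lemma 6 to $N$ copies of $G$ glued at one vertex. This gives $N\log\kappa\le\beta Nm+9/8$; let $N\to\infty$. Sharpness follows from (3). $\square$

The denominator of $R$ divides $\kappa$, by (1). So the next statement contains the lower bound in Theorem 1.

**Proposition 7.** *A network with $m$ edges and resistance $R$ satisfies $m\ge R+\gamma\log\kappa$.*

**Proof.** Allow the terminals to coincide, in which case this is Theorem 2. Let $G$ be a counterexample with the fewest edges. Then $R>0$ and $G$ has no loop. It has no bridge, since contracting a bridge preserves $\kappa$ and lowers $R$ by at most $1$.

Suppose a nonterminal vertex $v$ has degree $2$. Let $r$ be the resistance between its neighbors in $G-v$, so that $\kappa=(r+2)\kappa(G-v)$. If $r\le1$, then $G-v$ is a smaller counterexample, because $\gamma\log3<2$ and deletion does not lower $R$.

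If $r>1$, contract an edge at $v$. Let $U$ be the voltage between the neighbors of $v$ when a unit current passes between the terminals of $G-v$. Reciprocity and the maximum principle give $|U|\le r$. A resistor of value $t$ between these neighbors lowers the terminal resistance by $U^2/(r+t)$. So the contraction lowers $R+\gamma\log\kappa$ by at most
$$\frac{r^2}{(r+1)(r+2)}+\frac\gamma{r+1}\le1,$$
where we used $\gamma<5/3$. Again we get a smaller counterexample. Thus all nonterminal degrees are at least $3$.

Put infinitely many copies of $G$ in series and pass a unit current through them. Let $\phi$ be the potential, increasing from $0$. Each level not containing a vertex is crossed by at least two edges, with total current $1$. Hence consecutive values of $\phi$ differ by at most $1/2$. We can therefore choose vertices $v_0,v_1,\ldots$, starting at the first terminal, with
$$\ell_j=\phi(v_j)-\phi(v_{j-1})\in[0.6,1.1].$$

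Take $H$ as in (3), with an Euler circuit $w_0,\ldots,w_{2n}=w_0$. Keep the first $N$ copies of $G$, where $N$ is least such that they contain $v_0,\ldots,v_{2n}$. Then $NR=\sum_{j\le2n}\ell_j+O(1)$. Form $G'$ by identifying $v_i$ with $v_j$ whenever $w_i=w_j$. This graph has at least $n$ vertices of degree at least $6$. It has no loops, since identified vertices differ in potential by more than $1$.

By repeated use of (1), $\kappa(G')/\kappa^N$ is the Gram determinant of the dipoles $e_{v_i}-e_{v_j}$ of a minimal set of these identifications. The quadratic form here is
$$d\mapsto\max_f\big(2d\cdot f-\mathcal E(f)\big),$$
with $\mathcal E$ the Dirichlet energy. Cauchy–Schwarz on each edge gives $\mathcal E(\psi\circ\phi)\le\int\psi'^2$, since a unit current crosses each level. So this form dominates the corresponding form for a path $v_0,\ldots,v_{2n}$ with resistances $\ell_j$.

The identifications turn that path into $H$. By Jensen's inequality,
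$$\log\frac{\kappa(G')}{\kappa^N}\ge\log\sum_T\prod_{j\notin T}\ell_j\ge\log\kappa(H)+\sum_j\Pr(j\notin T)\log\ell_j,$$
where $T$ runs over the spanning trees of $H$, with the uniform measure.

The probability that $j\in T$ is the resistance across edge $j$ in $H$. It is at least $\frac12-o(1)$, as one sees by shorting everything outside a large tree-like ball. These $2n$ probabilities sum to $n-1$, so their total deviation from $\frac12$ is $o(n)$. Now (3), and Lemma 6 for $G'$, give
$$N\log\kappa+\sum_{j=1}^{2n}\Big(\beta+\frac12\log\ell_j+\frac1{40}\Big)\le\beta Nm+o(n).$$
Each summand is at least $\beta\ell_j$: check this at $0.6$ and $1.1$ and use concavity. Dividing by $N$ and passing to the limit gives $\log\kappa+\beta R\le\beta m$, a contradiction. $\square$

## 4. One efficient block

Having many spanning trees is not enough, since the fraction (1) may cancel.

**Lemma 8.** *For every $\epsilon>0$ there are networks, with arbitrarily large numbers $\ell$ of edges, whose effective conductance in lowest terms has numerator $P_0\ge e^{(\beta-\epsilon)\ell}$.*

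**Proof.** Free groups are residually finite. So there is a finite group $\Omega$, of order $w$ say, generated by $\sigma,\tau$ with no relation of length at most $g$. Take the vertex set $\Omega\times\{1,\ldots,n\}$, together with a ground vertex $o$ which stands for all of layers $0$ and $n+1$. Join $(\omega,j)$ to $(\omega\tau,j)$ for $1\le j\le n$, and to $(\omega\sigma,j+1)$ for $0\le j\le n$.

The Laplacian with $o$ removed is $4(I-\Pi)$, where $\Pi$ is the transition matrix of the killed walk. The diagonal entries of $\Pi^j$ are at most $\pi_j$ for $j\le g$. For every $j$ they are at most $\binom{2j}j4^{-j}\le j^{-1/2}$, because the layer coordinate must return. By (2),
$$\log\det4(I-\Pi)=wn\log4-\sum_j\frac{\operatorname{tr}\Pi^j}j\ge2wn(\beta-g^{-1/2}).\tag{5}$$

Number the first layer $1,\ldots,w$ and add a path through it. Let $L$ be the new Laplacian with $o$ removed, and put
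$$f(y)=\det\big(L+\operatorname{diag}(y_1,\ldots,y_w,0,\ldots,0)\big).$$
The **content** of $f$, meaning the greatest common divisor of its coefficients, is $1$. To see this, work modulo any prime. A vector in $\ker L$ which vanishes on the first layer vanishes on each layer in turn. Hence $\ker L$ projects isomorphically onto the coordinates in some subset $I$ of the first layer. The other coordinates span a complement to the radical of the symmetric form $L$, so their principal minor is nonzero. This minor is the coefficient of $\prod_{i\in I}y_i$.

We now substitute integers in $[0,Y)$ for $y_w,\ldots,y_2$ in turn. This amounts to adding edges to $o$, and the graph never has more than $\ell'=2wn+2w+wY$ edges.

When $y_i$ is reached, write the current polynomial as its content times $f_0+y_if_1$. By Jacobi's identity, the coefficients of $1,y_1,y_i,y_1y_i$ in the current polynomial form a $2\times2$ matrix of determinant $-\mu^2$, where $\mu$ is the $(1,i)$ cofactor of the current matrix. Here $\mu\ne0$, because $1$ and $i$ are connected without using $o$. The four coefficients count spanning trees, so $\mu^2\le4^{\ell'}$.

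Let $c_t$ be the content of $f_0+tf_1$. It divides $\mu^2$, and $\gcd(c_t,c_{t'})$ divides $t-t'$. A product of positive integers is at most their least common multiple times the product of their pairwise greatest common divisors. Thus $\prod_{t<Y}c_t\le4^{\ell'}Y^{Y^2}$, and we can choose $y_i=t$ with $c_t\le4^{\ell'/Y}Y^Y$.

At the end the polynomial is $a+by_1$, and $a/b$ is the conductance between $1$ and $o$. We have $\gcd(a,b)\le(4^{\ell'/Y}Y^Y)^w$, while $a$ is at least the determinant in (5). So
$$\log P_0\ge2wn(\beta-g^{-1/2})-\frac{w\ell'\log4}Y-wY\log Y.$$
Choose $g$, then $Y$, then $n$ sufficiently large. $\square$

Fix such a network, with $P_0\ge2$, and call it the **block**. Let $c$ be its conductance.

## 5. Computing with a symmetric network

The next lemma is the familiar double cover for diagonally dominant matrices [G]. The point for us is that the blocks do not have to be doubled.

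**Lemma 9.** *Suppose the positive definite form $E(z)=z^TMz$ is a sum of $n$ terms $2cz_u^2$ and of further terms $c_e(z_u\pm z_v)^2$ or $c_ez_u^2$, with $c_e$ positive rationals. Then for any index $t$,*
$$\rho\big(2(M^{-1})_{tt}\big)\le n\ell+2\sum_es(c_e).$$

**Proof.** Take two vertices $u^+,u^-$ for each variable, and one more vertex $o$. For a term $2cz_u^2$, join $u^+$ to $u^-$ by one block. For each other term use two networks of conductance $c_e$, placed as follows:

- on $u^+v^+$ and $u^-v^-$ for $c_e(z_u-z_v)^2$;
- on $u^+v^-$ and $u^-v^+$ for $c_e(z_u+z_v)^2$;
- on $u^+o$ and $u^-o$ for $c_ez_u^2$.

Regard each inserted network as one weighted edge, and hold $t^\pm$ at potentials $\pm1$. By symmetry and convexity, the energy has a minimizer equal to $\pm z_u$ at $u^\pm$ and $0$ at $o$. Such a function has energy $2E(z)$. The minimum is therefore $2/(M^{-1})_{tt}$, and the resistance is $4$ divided by this. $\square$

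The **slack** of row $u$ of a symmetric matrix $M$ is $M_{uu}-\sum_{v\ne u}|M_{uv}|$. Slack is superadditive in $M$. With suitable signs,
$$z^TMz=\sum_{u<v}|M_{uv}|(z_u\pm z_v)^2+\sum_u(\text{slack of }u)\,z_u^2.\tag{6}$$
So Lemma 9 can handle any rational matrix with nonnegative slacks.

We think of $M^{-1}$ as the covariance of the Gaussian vector with density proportional to $e^{-E/2}$. Two operations will be used.

- Adding new variables $V$ and a term $(V-\Lambda z)^T\Gamma^{-1}(V-\Lambda z)$ leaves the law of $z$ unchanged. It makes $V$ equal to $\Lambda z$ plus independent noise of covariance $\Gamma$.
- Setting some variables to zero in $E$ conditions on their vanishing. This does not increase the bound in Lemma 9.

The blocks will sit in chains. Write $2c+5=P/D$ in lowest terms. Since $2c+5$ and $c$ have denominators differing by a factor of at most $2$, we have $P-D\ge P_0$. Let $A_n$ be the $n\times n$ tridiagonal matrix with diagonal entries $P/D$ and neighboring entries $-1$. The integers $u_n=D^n\det A_n$ satisfy
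$$u_0=1,\qquad u_1=P,\qquad u_{n+1}=Pu_n-D^2u_{n-1}.$$
By induction $u_{n+1}\ge(P-D)u_n$, so $u_n\ge P_0^n$. Also $\log u_n=n\log\theta+O(1)$, where $\theta$ is the larger root of $\theta^2-P\theta+D^2$.

This is a Lucas sequence with coprime parameters. Thus $u_n$ is prime to $D$, and $u_n,u_{n'}$ are coprime whenever $n+1,n'+1$ are. In particular
$$\lambda_n:=(A_n^{-1})_{11}=Du_{n-1}/u_n$$
is in lowest terms.

**Lemma 10.** *For every integer column vector $v$ there is an integer matrix $\Xi$, with $n$ columns and all entries in $[-P,P]$, such that $\Xi A_n^{-1}\Xi^T-\lambda_nvv^T$ is an integer matrix.*

**Proof.** Let $x_i$ be the integer vector obtained by rounding $v_i(DA_n)^{-1}e_1$. Take as row $i$ the transpose of $v_ie_1-DA_nx_i$. Its entries are integers of size at most $(P+2D)/2\le P$. The $(i,j)$ entry of $\Xi A_n^{-1}\Xi^T$ is
$$\lambda_nv_iv_j-Dv_i(x_j)_1-Dv_j(x_i)_1+D\,x_i^T(DA_n)x_j.\qquad\square$$

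## 6. A descent

The chains supply only the special denominators $u_n$. We now write an arbitrary fraction as a continued fraction of bounded length whose entries have almost no other denominators.

Fix $k$. Let $p\to\infty$, let $2\le K\le p^{o(1)}$, and let $y_0$ be a rational with denominator between $p^{1-o(1)}$ and $p$.

**Lemma 11.** *For large $p$ there are rationals $y_1,\ldots,y_k\in[K/2,K]$, positive integers $n_1,\ldots,n_k$, and integers $\xi_0,\ldots,\xi_{k-1},\eta_1,\ldots,\eta_k$ with the following properties. Put*
$$t_i=y_i+\xi_i^2/y_{i+1}\quad(0\le i<k),\qquad t_k=y_k.$$
*Then $u_{n_1}\cdots u_{n_k}\le p$, and the numbers $t_0$ and $t_i-\eta_i^2\lambda_{n_i}$ $(1\le i\le k)$ have a common denominator $Q\le p^{0.9^k+o(1)}$.*

**Proof.** Put $x_0=y_0$, and $x_i=y_i-\eta_i^2\lambda_{n_i}$ for $i\ge1$. Suppose $x_i$ has been constructed and has denominator $q_i$, with $p^{0.8^i-o(1)}\le q_i\le p$.

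Consider the $n$ for which $n+1$ is prime and $q_i^{0.1}\le u_n\le q_i^{0.2}$. Their number tends to infinity, and the corresponding $u_n$ are pairwise coprime. So for one of them, the part $q''$ of $q_i$ composed of primes dividing $u_n$ is $p^{o(1)}$. Put $n_{i+1}=n$, $u=u_n$ and $q'=q_i/q''$. Then $q'$ is prime to $uq''$, and
$$x_i=b/q'+b'/q''$$
for integers $b,b'$ with $b$ prime to $q'$.

We look for an integer $r\in[q'/(uK),\,2q'/(uK)]$, prime to $uq'$, such that
$$\xi_i^2\,ur\equiv-b\pmod{q'},\qquad \eta_{i+1}^2\,Du_{n-1}r\equiv q'\pmod u$$
have solutions $\xi_i,\eta_{i+1}$. This asks that $r$ lie in a given coset of the squares in $(\mathbb Z/uq')^\times$. The modulus is at most $q_i^{1.2}$ and the interval has length at least $q_i^{0.8-o(1)}$. So $r$ exists by the Pólya–Vinogradov inequality (Lemma 15 in the appendix).

Set $y_{i+1}=q'/(ur)$. By the first congruence, the denominator of $x_i+\xi_i^2/y_{i+1}$ divides $q''$. By the second,
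$$x_{i+1}=\frac{q'-\eta_{i+1}^2Du_{n-1}r}{ur}$$
has denominator exactly $q_{i+1}=r$. Finally
$$q_i^{0.8-o(1)}\le q_{i+1}\le q_i/u\le q_i^{0.9}.$$
This continues the induction and gives $\prod u_{n_i}\le p$. For $Q$ take $q_k$ times the product of the $k$ numbers $q''$. $\square$

## 7. The upper bound

By adding resistors in series, it suffices to realize $R\in[1,2)$ with denominator $p$. We fix the block, then $k$, then a large even integer $N$, and let $p\to\infty$. Constants in $O(1/N)$ depend only on the block and on $k$. Put
$$h=\lceil\log_2\log_2p\rceil,\qquad K=9^hN^2,\qquad y_0=KR/2\in[K/2,K],$$
and apply Lemma 11. With $n=n_1+\cdots+n_k$ we have
$$n\le\frac{\log p}{\log P_0}\le2^h.\tag{7}$$

**The target covariance.** Let $T$ be the symmetric tridiagonal matrix, indexed by $0,\ldots,k$, with $T_{ii}=t_i$ and $T_{i,i+1}=\xi_i$. Then $T=B\Delta B^T$. Here $\Delta=\operatorname{diag}(y_i)$, and $B$ is the identity with additional entries $B_{i,i+1}=\xi_i/y_{i+1}$.

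Choose an upper unitriangular $W$, with entries in $N^{-1}\mathbb Z$, such that the off-diagonal entries of $WB$ have size at most $1/N$. This is done by rounding along each row from left to right. Put $Z=K^{-1}WTW^T$. Since $WB$ is upper unitriangular,
$$Z=\Delta/K+O(1/N),\qquad (Z^{-1})_{00}=K/y_0=2/R.\tag{8}$$

Let $A=A_{n_1}\oplus\cdots\oplus A_{n_k}$. Apply Lemma 10 to $A_{n_i}$ with $v=\eta_iNWe_i$, and place the resulting matrices side by side. By Lemma 11, this gives a $(k+1)\times n$ integer matrix $\Xi$, with entries in $[-P,P]$, such that
$$9^hN^4Z-\Xi A^{-1}\Xi^T\quad\text{has entries in }Q^{-1}\mathbb Z.\tag{9}$$

**The circuit.** We build a form $E$ in four steps. The second uses the idea, familiar from Lupanov's circuits [Lu], of collecting inputs with equal coefficients before multiplying.

*Step 1.* Start with $z^TAz$, where $z\in\mathbb R^n$.

*Step 2.* Partition the $n$ variables into classes $S$ according to their column $\Xi_S$ of $\Xi$. There are at most $J=(2P+1)^{k+1}$ classes, a number independent of $p$.

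Within each class, group the variables in pairs, leaving at most one singleton. For each group add a new variable $v$, and the term $(3v-v'-v'')^2$ or $(3v-v')^2$, where $v',v''$ are the members of the group. Repeat with the new variables, for $h$ rounds in all. This uses at most $|S|+h$ new variables. By (7) it ends with a single variable
$$r_S=3^{-h}\sum_{j\in S}z_j+\text{noise}.$$
The noises are independent of each other and of $z$. Their variances lie in $9^{-h}\mathbb Z$ and are at most $\sum_{j\ge0}2^j9^{-j-1}=1/7$. Since $A\succeq3I$, we have $\operatorname{Var}r_S\le1$.

*Step 3.* Add variables $X\in\mathbb R^{k+1}$ and the term $|X-N^{-1}\sum_Sr_S\Xi_S|^2$. Then $\operatorname{Cov}X=I+O(1/N)$, and
$$9^hN^2\operatorname{Cov}X-\Xi A^{-1}\Xi^T\quad\text{is an integer matrix.}\tag{10}$$

*Step 4.* Put $\Gamma=Z-N^{-2}\operatorname{Cov}X$. By (8), $\Gamma=\Delta/K+O(1/N)$, which is positive definite for large $N$. Add variables $V\in\mathbb R^{k+1}$ and the term $(V-X/N)^T\Gamma^{-1}(V-X/N)$.

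Now $\operatorname{Cov}V=Z$ exactly. Set $V_1=\cdots=V_k=0$. By (8), the conditional variance of $V_0$ is $R/2$. So the network of Lemma 9 will have resistance exactly $R$.

**The cost.** It remains to decompose $E$ as Lemma 9 requires. Write
$$E=2c\sum_jz_j^2+E'+E'',$$
where $E''$ consists of $3\sum_Sr_S^2$ and the terms from Steps 3 and 4.

Every row of $A-2cI$ has slack at least $3$. Each term in Step 2 contributes slack at least $3$ to its new variable, and at least $-3$ to each old one. Hence $E'$ has an integer matrix with nonnegative slacks. By (6) it is a sum of terms with $c_e=1$. Their number is at most its trace, which is at most $16n+10Jh$. So $E'$ costs at most $32n+o(\log p)$ edges.

The form $E''$ has at most $J+2k+2$ variables. Its matrix is within $O(1/N)$ of a diagonal matrix with entries in $[1,3]$. The entries in the rows $r_S$ are multiples of $N^{-2}$. By (9) and (10), $9^hN^4Q\,\Gamma$ is an integer matrix. By Cramer's rule, all entries of $E''$ therefore have a common denominator $Q_1$ with
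$$\log Q_1\le(k+1)\log Q+o(\log p).$$

Decompose $E''$ by (6). Very small coefficients would be expensive in (4), so we remove them. For each pair $v,v'$ of coordinates of $(X,V)$, add $1/N$ to the coefficients of both $(v+v')^2$ and $(v-v')^2$, and subtract $2/N$ from those of $v^2$ and $v'^2$. This does not change the form. For large $N$, all nonzero coefficients now lie in $[N^{-2},4]$.

The terms involving some $r_S$ are bounded in number and have bounded denominators. There are $O(k^2)$ other terms. By (4), $E''$ costs at most $(C'k^30.9^k+o(1))\log p$ edges, with $C'$ absolute.

Lemmas 8 and 9, with (7), give
$$\frac{\rho(R)}{\log p}\le\frac{\ell+32}{(\beta-\epsilon)\ell}+C'k^30.9^k+o(1),$$
uniformly in $R$. Take $\epsilon$ small and $\ell,k$ large. This proves Theorem 1. $\square$

**Proof of Corollary 3.** By Theorem 2, both tree counts in (1) are at most $e^{\beta m}$, so there are at most $e^{2\beta m}$ resistances. By Theorem 1, for large $m$ every fraction in $[1,2)$ with denominator at most $e^{(\beta-\epsilon)m}$ occurs. $\square$

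## 8. Proof of Theorem 4

The notation in this section is independent of Sections 3–7. Besides (4) we use $s(x+y)\le s(x)+s(y)$. Let $\mathcal F(X)$ be the set of rationals in $[1,2)$ with denominator at most $X$, so that $|\mathcal F(X)|\asymp X^2$. Define
$$\nu(X,\alpha)=\#\{x\in\mathcal F(X):s(x)\le\alpha\log X\},\qquad \gamma_\square=\inf\Big\{\alpha:\limsup_{X\to\infty}\frac{\log\nu(X,\alpha)}{\log X}=2\Big\}.$$
Then $\gamma\le\gamma_\square<\infty$, by Theorem 1 and (4). For $\alpha<\gamma_\square$, the definition gives $\nu(X,\alpha)=O(X^{2-\delta})$ for some $\delta>0$. We must prove the matching upper bound on $s$.

**Lemma 12.** *Let $z\ge\max\{2,\log X\}$, and let $M$ have at most $z$ distinct prime factors. For each $x\in\mathcal F(X)$ there are positive integers $d\le c\le2d\le z^{O(1)}$ such that*
$$x^*=1+\frac1{x+c/d}$$
*has denominator prime to $M$. In particular $x^*\in\mathcal F(Xz^{O(1)})$ and $s(x^*)\le s(x)+O(\log z)$, and $x^*$ determines $x$ up to $z^{O(1)}$ possibilities.*

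**Proof.** Any $z^{O(1)}$ consecutive terms of a progression $u+jv$, with $\gcd(u,v)=1$, include one prime to a given integer with at most $2z$ prime factors [I]. Write $x=q/p$. First choose a sufficiently large $d\le z^{O(1)}$ prime to $p$. Then choose $c\in[d,2d]$ with $qd+cp$ prime to $M$. The denominator of $x^*$ divides $qd+cp$. $\square$

**Lemma 13.** *If $\alpha>\gamma_\square$, then $\nu(X,\alpha)=X^{2-o(1)}$.*

**Proof.** Let $x_i\in\mathcal F(X_i)$ for $i=1,2$, where $X_1X_2\le e^t$ and $t$ is large. Use Lemma 12 to make the denominator of $x_1^*$ prime to that of $x_2$ and to all primes below $e^{\sqrt t}$. Put $y=x_1^*+x_2$. Then
$$1+1/y\in\mathcal F(X_1X_2e^{O(\sqrt t)}),\qquad s(1+1/y)\le s(x_1)+s(x_2)+O(\sqrt t).$$
The denominator of $y$ is the product of the two coprime denominators. It has $O(t)$ prime factors, of which $O(\sqrt t)$ belong to $x_1^*$. Knowing which ones determines $x_1^*$ and $x_2$ modulo $1$, and hence exactly. So the map $(x_1,x_2)\mapsto1+1/y$ is at most $e^{O(t^{2/3})}$ to one.

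Call a triple $(t,\sigma,v)$ **attainable** if at least $e^{v+At^{2/3}}$ elements $x$ of $\mathcal F(e^{t-At^{2/3}})$ have $s(x)\le\sigma-At^{2/3}$. When $t_1/t_2\in[1/2,2]$ we have
$$t_1^{2/3}+t_2^{2/3}\ge1.2\,(t_1+t_2)^{2/3}.$$
So for a large absolute constant $A$, the sum of two attainable triples with such large $t_1,t_2$ is attainable. Splitting $j$ into nearly equal halves, we see by induction that $j$ times such a triple is attainable for every $j\ge1$.

For any $\delta>0$, the definition of $\gamma_\square$ supplies arbitrarily large $t$ for which $(t,\alpha t,(2-\delta)t)$ is attainable. Fix one, and take $j=\lfloor(\log X)/t\rfloor$. This gives $\nu(X,\alpha)\ge X^{2-\delta-o(1)}$. $\square$

Next we show that one of these cheap rectangles can be cut out of almost any larger one.

**Lemma 14.** *Fix $\alpha>\gamma_\square$ and $0<\eta<1/10$. Put $H=X^{1/10}$, $L=\lceil X^\eta\rceil$ and $d=40L$. All but $X^{2-\eta/3+o(1)}$ elements of $\mathcal F(X)$ can be written*
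$$x=\frac cd+\frac1{j+a/b+x'},\tag{11}$$
*where $c\in[d/2,2d]$ is an integer, $j\in\{1,2,3\}$, $x'\in\mathcal F(X^{0.9+2\eta})$, $a/b\in\mathcal F(H)$ and $s(a/b)\le(\alpha+o(1))\log H$.*

**Proof.** We may discard denominators below $X^{1/2}$. Fix any other denominator $p\le X$. By Lemmas 12 and 13 there is a set $S\subset\mathcal F(H)$ of $H^{2-o(1)}$ fractions $a/b$ of the required cost, with $b$ prime to $pd$. After removing a negligible part of $S$, we may assume $b\ge HX^{-\eta/2}$. All estimates are uniform in $p$.

Divide $[0,2d)$ into $80$ intervals of $L$ integers. For one such interval $I$ and an integer $q\in[p,2p)$, let $f(q)$ count the pairs $(c,a/b)\in I\times S$ with
$$q\equiv p(c\bar d+b\bar a)\pmod{b^2}.\tag{12}$$
Bars denote modular inverses. The mean of $f$ is $\mu+O(LH^2/p)$, where $\mu=L\sum_Sb^{-2}\ge LX^{-o(1)}$.

For the second moment, take two pairs $(c,a/b)$ and $(c',a'/b')$, and put $g=\gcd(b,b')$. Their congruences are compatible exactly when
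$$c-c'\equiv d(b'\bar a'-b\bar a)\pmod{g^2},\tag{13}$$
and then the common solutions have density $g^2/(bb')^2$. Replacing frequencies by densities makes a total error $O(L^2H^4/p)=O(L^2X^{-1/10})$.

Given the two fractions, at most $L(L/g^2+1)$ pairs $c,c'$ satisfy (13). So the terms with $g\le L^{1/3}$ contribute at most $\mu^2(1+L^{-1/3})$.

For larger $g$, fix $b=gb_1$ and $b'=gb_1'$. Condition (13) forces $c\equiv c'\pmod g$, which leaves at most $L(L/g+1)$ pairs $c,c'$. For each pair, it prescribes $b_1'\bar a'-b_1\bar a$ modulo $g$. As $b_1,b_1'$ are coprime, this leaves at most $gb_1b_1'$ pairs $a,a'$. These terms contribute at most
$$\sum_{L^{1/3}<g\le H}\ \sum_{b_1,b_1'\le H}\frac{L(L/g+1)}{gb_1b_1'}=O(L^{5/3}\log^3X).$$
By Chebyshev's inequality, $f(q)=0$ for a proportion at most $X^{-\eta/3+o(1)}$ of the $q$. Discard these, for each of the $80$ intervals.

For a remaining $x=q/p$, one of the intervals lies inside $[d(x-\frac14),d(x-\frac15)]$. Take a solution of (12) with $c$ in that interval, and put $e=qd-cp$. Then $1/(x-c/d)=pd/e\in[4,5]$, and (12) reads $ae\equiv bpd\pmod{b^2}$. Hence $e=be'$ with $ae'\equiv pd\pmod b$. It follows that
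$$\frac{pd}e-\frac ab=\frac{pd-ae'}{be'}\in(2,4]$$
has denominator at most $e'\le pd/(4b)\le X^{0.9+2\eta}$. Write this number as $j+x'$. $\square$

Let $\gamma^+$ be the infimum of those $\alpha^+$ for which, for some $\delta>0$, only $O(X^{2-\delta})$ elements of $\mathcal F(X)$ have $s(x)>\alpha^+\log X$. It is finite by (4). Take such $\alpha^+$ and $\delta$, and apply Lemma 14 with $\eta<\delta/10$.

By (11), $x$ is determined by $c,j,a/b,x'$. So the number of $x$ whose $x'$ is exceptional for $\alpha^+$ is
$$O\big(dH^2X^{(0.9+2\eta)(2-\delta)}\big)=O(X^{2+5\eta-0.9\delta}),$$
which is a power saving. For the other $x$ covered by the lemma,
$$s(x)\le s(c/d)+3+s(a/b)+s(x')\le\big(0.1\alpha+0.9\alpha^++O(\eta)+o(1)\big)\log X.$$
Let $\eta\to0$, and then let $\alpha\downarrow\gamma_\square$ and $\alpha^+\downarrow\gamma^+$. We get $\gamma^+\le0.1\gamma_\square+0.9\gamma^+$, so $\gamma^+\le\gamma_\square$.

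Finally, for any $\delta'>0$ only $O(X^{2-2\delta'})$ fractions have $p\le X^{1-\delta'}$. We may therefore replace $\log X$ by $\log p$. $\square$

## 9. Problems

**Problem 1.** *What is $\gamma_\square$? Does Theorem 4 hold with only finitely many exceptions for each $\epsilon$?*

The sorting of variables into classes in Section 7 uses crossings in an essential way, so that argument does not apply to tilings.

**Problem 2.** *How large can $\rho(q/p)-q/p-\gamma\log p$ be?*

**Problem 3.** *Can networks as in Theorem 1 be found, for $q<2p$, in time polynomial in $\log p$?*

Our descent takes square roots modulo composite numbers, which in general is as hard as factoring.

## 10. Appendix

We include the standard estimate used in Section 6.

**Lemma 15.** *For large $M$, every interval $I$ of length at least $M^{3/5}$ contains an integer from each coset of the squares in $(\mathbb Z/M)^\times$.*

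**Proof.** The number of integers of $I$ in the coset of $b$ is a positive multiple of $\sum_\chi\chi(b)\sum_{r\in I}\chi(r)$, where $\chi$ runs over the real characters modulo $M$. There are at most $2^{\omega(M)+1}=M^{o(1)}$ of these. The principal character contributes
$$|I|\varphi(M)/M+O(2^{\omega(M)})\ge M^{3/5-o(1)}.$$
Each other character contributes $O(\sqrt M\log M)$, by the Pólya–Vinogradov inequality. $\square$
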